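# Maximal metrics for the first eigenvalue on conformally flat tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nadirashvili proved that the flat equilateral metric maximizes the first Laplace eigenvalue among all metrics of a given area on the two-torus. We extend this theorem to every dimension. For each conformally flat metric on $\mathbb T^n$ we prove that $\lambda_1\mathrm{Vol}^{2/n}\le 4\pi^2\gamma_n$, where $\gamma_n$ is Hermite's constant. Equality holds exactly for the flat tori whose dual lattice gives a densest lattice sphere packing. In particular, the maximizers in dimensions 8 and 24 come from $E_8$ and the Leech lattice. We also obtain a sharp bound for metrics conformal to products, and we compute the conformal volume on an open set of flat tori in each dimension.

## 1. Introduction and main results

### 1.1. Berger's problem on tori

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $\lambda_1(g)$ be the first positive eigenvalue of its Laplacian. We study the scale-invariant quantity
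$$\Lambda(g)=\lambda_1(g)^{n/2}\,\mathrm{Vol}(M,g).$$
Berger [B] found that the equilateral torus maximizes $\Lambda$ among flat two-tori, and asked whether it does so among all metrics on $\mathbb T^2$. Nadirashvili [N] proved that it does.

For $n\ge3$ the functional $\Lambda$ is unbounded on every closed manifold [CD], so the class of metrics has to be restricted. Uniformization suggests the following class.

**Definition 1.1.1.** A metric on $\mathbb T^n$ is *conformally flat* if it is conformal to a flat metric.

For $n=2$ this includes every metric. For $n\ge3$ it includes every locally conformally flat metric on $\mathbb T^n$, by Kuiper's theorem [Ku]. Berger's problem in dimension $n$ is to find the supremum of $\Lambda$ over conformally flat metrics on $\mathbb T^n$, and the metrics attaining it.

The supremum is finite by the non-sharp estimates of [Ha]. One cannot find it by comparing each metric with the flat metric in its conformal class. Indeed, the supremum over any class is at least the value on the round sphere [CE], while the flat value can be arbitrarily small. See also [Na].

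### 1.2. Immersions by first eigenfunctions and symmetry

**Definition 1.2.1.** A metric is *$\lambda_1$-minimal* if a constant multiple of it admits a minimal isometric immersion into a unit sphere by first eigenfunctions.

Such a metric maximizes $\Lambda$ in its own conformal class ([LY], [EI]). This handles certain special flat tori. The closest earlier work in higher dimensions is that of Lü, Wang and Xie [LWX]. They classified the $\lambda_1$-minimal conformally flat tori of dimensions 3 and 4, and solved Berger's problem among flat metrics in those dimensions. To our knowledge, the conformally flat problem has remained open for every $n\ge3$. In dimension two, the maximizer is now known in each conformal class ([Mo], [Mu]).

Our construction resembles the method by which Jakobson, Nadirashvili and Polterovich [JNP] found the $\lambda_1$-minimal metric on the Klein bottle. They decompose the first eigenfunctions into Fourier modes under a circle of conformal symmetries. The conditions that these functions map into a sphere, and do so conformally, give a closed system for the amplitudes. A separate argument shows that the eigenvalue is the first one.

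On $\mathbb T^n$ the symmetry group is transitive, so the amplitudes are constants and the system is linear. We solve it in *every* flat conformal class, using the first eigenfunctions of an auxiliary flat metric. The resulting immersions are usually not minimal, and the main task is to bound the volumes of their Möbius images.

### 1.3. Maximal metrics on conformally flat tori

Hermite's constant is
$$\gamma_n=\max_{L}\ \frac{\min_{\xi\in L\setminus 0}|\xi|^2}{\mathrm{covol}(L)^{2/n}},$$
where $L$ runs over the lattices in $\mathbb R^n$. A lattice attaining the maximum is called *densest*.

**Theorem 1.3.1.** *Let $n\ge2$. Every conformally flat metric $g$ on $\mathbb T^n$ satisfies*
$$\lambda_1(g)\,\mathrm{Vol}(\mathbb T^n,g)^{2/n}\le4\pi^2\gamma_n .$$
*Equality holds if and only if $g$ is flat and its dual lattice is densest.*

The densest lattice is known, and is unique up to similarity, for $n\le8$ and $n=24$ ([CS], [CK]). In these dimensions the maximal metric is therefore explicit and unique up to isometry and scaling:

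| $n$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 24 |
|---|---|---|---|---|---|---|---|---|
| dual lattice | $A_2$ | $A_3$ | $D_4$ | $D_5$ | $E_6$ | $E_7$ | $E_8$ | Leech |
| $\gamma_n^{\,n}$ | $4/3$ | $2$ | $4$ | $8$ | $64/3$ | $64$ | $2^8$ | $4^{24}$ |

Theorem 1.3.1 is the case $m=0$ of a statement about products.

**Theorem 1.3.2.** *Let $g_0$ be a flat metric on $\mathbb T^d$, and let $(N_1,g_1),\dots,(N_m,g_m)$ be closed connected manifolds with $\lambda_1$-minimal metrics. Assume that $d+m\ge2$. If $g$ is conformal to $g_0\oplus a_1g_1\oplus\dots\oplus a_mg_m$ for some constants $a_k>0$, then*
$$\Lambda(g)\le(4\pi^2\gamma_d)^{d/2}\prod_{k=1}^m\Lambda(g_k).$$
*Equality holds if and only if $g$ is a constant multiple of this product, all its factors have the same first eigenvalue, and the dual lattice of $g_0$ is densest. For $d=0$ the torus factor is omitted.*

For example, among metrics conformal to products $\mathbb S^p(a)\times\mathbb S^q(b)$ with arbitrary radii, the minimal Clifford product is maximal. The Klein bottle of [JNP] is another admissible factor.

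Both theorems are proved in section 3.

**Remark.** For $n=2$, immersions by the eigenfunctions of a second flat metric were used in [MR] and [EIR]. Bryant [Br] computed the largest areas of their Möbius images, and Kang [Ka] used this to reprove Nadirashvili's theorem. Our argument needs neither such explicit computations nor an existence theory for maximal metrics.

### 1.4. Interpretation in terms of conformal volume

The conformal volume of Li and Yau [LY] is
$$V_c(M,g)=\inf_\Psi\sup_\sigma\mathrm{Vol}(\sigma\circ\Psi).$$
Here $\Psi$ runs over conformal immersions into unit spheres of any dimension, and $\sigma$ over Möbius transformations of the target. A lattice is *extreme* if it locally maximizes the quotient defining $\gamma_n$.

**Theorem 1.4.1.** *Let $n\ge2$.*

*(a) The largest conformal volume of a flat $n$-torus is $(4\pi^2\gamma_n/n)^{n/2}$.*

*(b) Let $h$ be a translation-invariant metric on $\mathbb T^n$ whose dual lattice is extreme. Then, for every translation-invariant metric $G$ sufficiently close to $h$,*
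$$V_c(\mathbb T^n,G)=\Lambda(h)\,\frac{(\det_hG)^{1/2}}{(\mathrm{tr}_hG)^{n/2}} .$$
*Moreover, $\Lambda(g)\le\Lambda(h)$ for every metric $g$ conformal to such a $G$.*

Part (b) extends the two-dimensional formulas of [MR] and [Br] to higher dimensions, in a neighbourhood of each extreme lattice. The proof is in section 4.

## 2. A linear system for the immersion

### 2.1. Preliminaries

We write $\mathbb E$ for the mean with respect to normalized volume. For $v\in\mathbb R^{p+1}$ with $|v|<1$, let $\sigma_v$ be the standard Möbius transformation of $\mathbb S^p$ which multiplies lengths at $y$ by $\sqrt{1-|v|^2}/(1-v\cdot y)$. Then $\sigma_0$ is the identity, and every Möbius transformation is some $\sigma_v$ followed by an isometry.

If $\Phi:(M^n,G)\to\mathbb S^p$ is an isometric immersion, the volume of $\sigma_v\circ\Phi$ is
$$V(\Phi,v)=\mathrm{Vol}(M,G)\,(1-|v|^2)^{n/2}\,\mathbb E\,(1-v\cdot\Phi)^{-n}.\tag{2.1.1}$$
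For the identity map of $\mathbb S^n$ this does not depend on $v$. Hence a coordinate function $y_1$ on $\mathbb S^n$ satisfies
$$\mathbb E\,(A-By_1)^{-n}=(A^2-B^2)^{-n/2},\qquad A>B\ge0.\tag{2.1.2}$$

We recall the classical estimate of [LY] and [EI].

**Lemma 2.1.3.** *Let $n\ge2$, let $\Phi$ be as above, and let $g$ be conformal to $G$. There is a $v$ such that $\Lambda(g)\le n^{n/2}V(\Phi,v)$. If this $v$ is zero and equality holds, then $g$ is a constant multiple of $G$.*

**Proof.** By Hersch's centering lemma ([He], [LY]), there is a $v$ for which $\Psi=\sigma_v\circ\Phi$ has mean zero with respect to $g$. Write the metric induced by $\Psi$ as $\rho^2g$. Use the coordinates of $\Psi$ as test functions, sum, and apply Hölder's inequality:
$$\lambda_1(g)\mathrm{Vol}(g)\le n\int\rho^2\,dv_g\le n\,V(\Phi,v)^{2/n}\,\mathrm{Vol}(g)^{1-2/n}.$$
If equality holds, the coordinates of $\Psi$ lie in the first eigenspace. Applying the Laplacian to $|\Psi|^2=1$ then gives $n\rho^2=\lambda_1(g)$. For $v=0$ we have $G=\rho^2g$, which proves the last assertion. ∎

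### 2.2. Equivariant maps by first eigenfunctions

Write $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$, and represent flat metrics by constant positive definite matrices. For a flat metric $h$, the character $e^{i\xi\cdot x}$, $\xi\in\mathbb Z^d$, has eigenvalue $|\xi|_h^2=\xi^Th^{-1}\xi$. Consequently
$$\Lambda(h)\le(4\pi^2\gamma_d)^{d/2},\tag{2.2.1}$$
with equality exactly when the dual lattice is densest.

Suppose that $\lambda_1(h)=1$, and let $\pm\xi_1,\dots,\pm\xi_J$ be the integer vectors with $|\xi_j|_h=1$. For $w_j\ge0$ put
$$\Phi_0(x)=\big(\sqrt{w_1}\,e^{i\xi_1\cdot x},\dots,\sqrt{w_J}\,e^{i\xi_J\cdot x}\big).$$
This map induces a given flat metric $G_0$ precisely when
$$\sum_jw_j\,\xi_j\xi_j^T=G_0.\tag{2.2.2}$$
In that case $|\Phi_0|^2=\sum_jw_j=\mathrm{tr}_hG_0$, so the image lies in a sphere.

### 2.3. Solving the system

The following fact belongs to Voronoi's reduction theory ([V], [Ma]). We include the short proof.

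**Lemma 2.3.1.** *For every flat metric $G_0$ there is a flat metric $h$ with $\lambda_1(h)=1$ such that (2.2.2) has a solution with all $w_j\ge0$.*

**Proof.** Let $\mathcal R$ be the closed set of symmetric matrices $Q$ such that $\xi^TQ\xi\ge1$ for all $\xi\in\mathbb Z^d\setminus0$. Each $Q\in\mathcal R$ is positive semidefinite, since rational directions are dense. It is in fact definite. Otherwise the symmetric convex set $\{\xi^TQ\xi<1\}$ would have infinite volume, and by Minkowski's theorem it would contain a nonzero integer vector.

The function $Q\mapsto\mathrm{tr}(G_0Q)$ has compact sublevel sets in $\mathcal R$. Let $Q$ be a minimizer and put $h=Q^{-1}$. By scaling, $\lambda_1(h)=1$.

Since $Q$ is definite, near $Q$ the set $\mathcal R$ is defined by the finitely many inequalities belonging to $\xi_1,\dots,\xi_J$. Thus every symmetric $P$ with $\xi_j^TP\xi_j\ge0$ for all $j$ satisfies $\mathrm{tr}(G_0P)\ge0$. Farkas' lemma now gives (2.2.2). ∎

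## 3. Proof of Theorems 1.3.1 and 1.3.2

### 3.1. Reduction to a product of circles

The map $\Phi_0$ may involve many more than $d$ characters, with complicated relations among them. The next lemma replaces them by $d$ independent ones. The idea of choosing independent characters with the largest Fourier coefficients is suggested by Chang's lemma in additive combinatorics [Ch].

**Lemma 3.1.1.** *Assume (2.2.2), and put $\tau=\mathrm{tr}_hG_0$. Let $u_0=v_0\cdot\Phi_0$ with $v_0\in\mathbb R^{2J}$. Let $f$ be convex and $C^1$ on an open interval containing $[-|v_0|\sqrt\tau,|v_0|\sqrt\tau]$. Then there are $\mu_1,\dots,\mu_d>0$ and $b_1,\dots,b_d\ge0$ such that*
$$\sum_i\mu_i=\tau,\qquad\prod_i\mu_i\ge{\det}_hG_0,\qquad\sum_i\frac{b_i^2}{\mu_i}=|v_0|^2,$$
*and*
$$\mathbb Ef(u_0)\le\mathbb Ef\Big(\sum_ib_i\cos\theta_i\Big),$$
*where $\theta_1,\dots,\theta_d$ are independent uniformly distributed angles.*

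**Proof.** Put $m(\xi)=\big|\mathbb E[f'(u_0)e^{i\xi\cdot x}]\big|$. The vectors $\xi_j$ span $\mathbb R^d$, because $G_0$ is definite. Choose $\eta_1,\dots,\eta_d$ among them successively, so that $\eta_i$ maximizes $m$ over the $\xi_j$ outside the span of $\eta_1,\dots,\eta_{i-1}$. The numbers $m_i=m(\eta_i)$ are nonincreasing.

Apply the Gram–Schmidt process to $\eta_1,\dots,\eta_d$, with the inner product of $|\cdot|_h$, to obtain $e_1,\dots,e_d$. Define
$$\mu_i=\sum_jw_j\langle\xi_j,e_i\rangle_h^2 .$$
These are the diagonal entries of $G_0$ in an $h$-orthonormal frame. They are therefore positive, their sum is $\tau$, and their product is at least $\det_hG_0$ by Hadamard's inequality.

Fix $j$, and let $l$ be the least index with $\xi_j\in\mathrm{span}(\eta_1,\dots,\eta_l)$. Then $\xi_j$ was a candidate at step $l$, so $m(\xi_j)\le m_l\le m_i$ for all $i\le l$. Since $\sum_{i\le l}\langle\xi_j,e_i\rangle_h^2=|\xi_j|_h^2=1$, we get
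$$m(\xi_j)^2\le\sum_im_i^2\langle\xi_j,e_i\rangle_h^2 .$$
Multiply by $w_j$ and sum over $j$. With $A=(\sum_i\mu_im_i^2)^{1/2}$, this gives $\sum_jw_jm(\xi_j)^2\le A^2$. Hence
$$\mathbb E[f'(u_0)u_0]=v_0\cdot\mathbb E[f'(u_0)\Phi_0]\le|v_0|A.\tag{3.1.2}$$

If $A>0$, put $b_i=|v_0|\mu_im_i/A$. If $A=0$, take any $b_i\ge0$ with $\sum b_i^2/\mu_i=|v_0|^2$. In both cases
$$\sum_i b_i^2/\mu_i=|v_0|^2,\qquad\sum_ib_im_i=|v_0|A,\qquad\sum_ib_i\le|v_0|\sqrt\tau,$$
the last by the Cauchy–Schwarz inequality.

Choose phases $\alpha_i$ with $\mathbb E[f'(u_0)\cos(\eta_i\cdot x-\alpha_i)]=m_i$, and set
$$\hat u=\sum_ib_i\cos(\eta_i\cdot x-\alpha_i).$$
Then $\mathbb E[f'(u_0)\hat u]=|v_0|A$. Convexity and (3.1.2) give
$$\mathbb Ef(\hat u)\ge\mathbb Ef(u_0)+\mathbb E\big[f'(u_0)(\hat u-u_0)\big]\ge\mathbb Ef(u_0).$$

Finally, the $\eta_i$ are linearly independent integer vectors. The map $x\mapsto(\eta_i\cdot x)_i$ is thus a surjective endomorphism of $\mathbb T^d$, and it preserves Haar measure. So the angles $\theta_i=\eta_i\cdot x-\alpha_i$ are independent and uniform. ∎

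### 3.2. An ODE comparison

By a *height function of dimension $q$* we mean a function $u=e\cdot\iota$, where $e$ is a unit vector and $\iota$ is a minimal isometric immersion of a closed $q$-manifold into a unit sphere. It satisfies
$$\mathrm{div}\,\nabla u=-qu,\qquad|\nabla u|^2\le1-u^2 .$$
For example, $\cos\theta$ is a height function of dimension one. For the coordinate $y_1$ on $\mathbb S^n$, put $S(s)=\mathbb E\,e^{sy_1}$.

**Lemma 3.2.1.** *Let $u$ be a height function of dimension $q<n$. Put $\kappa=n/q$ and $Z(s)=\mathbb E\,e^{su}$. Then*
$$R(s)=\frac{Z(s/\kappa)^\kappa}{S(s)}$$
*is strictly decreasing on $[0,\infty)$, and $R(0)=1$.*

**Proof.** Integrating $\mathrm{div}(e^{su}\nabla u)$ gives, for $s\ge0$,
$$qZ'(s)=s\,\mathbb E\big[|\nabla u|^2e^{su}\big]\le s\big(Z(s)-Z''(s)\big).$$
For $y_1$ on $\mathbb S^n$ this is an equality, with $q$ replaced by $n$. Put $\phi(s)=(Z'/Z)(s/\kappa)$ and $F=S'/S$. The two relations become
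$$s(\kappa\phi'+\phi^2-1)+n\phi\le0,\qquad s(F'+F^2-1)+nF=0 .$$
Since $(\log R)'=\phi-F$, it suffices to show that $\delta=F-\phi$ is positive for $s>0$.

If $u\equiv0$, then $\phi=0<F$. Otherwise $u$ is nonconstant, so $\log Z$ has positive second derivative and $\phi'>0$. Subtracting the two relations, we obtain for $s>0$
$$\delta'+\Big(F+\phi+\frac ns\Big)\delta\ge(\kappa-1)\phi'>0 .$$
Thus $s^n\exp\big(\int_0^s(F+\phi)\big)\,\delta(s)$ is strictly increasing. It vanishes at $s=0$, so $\delta>0$ for $s>0$. ∎

### 3.3. Sums of independent height functions

The next proof writes the Möbius Jacobian as a superposition of exponentials. J. Bernstein has used this representation to compare conformal volume with the Colding–Minicozzi entropy.

**Proposition 3.3.1.** *Let $u_1,\dots,u_l$, $l\ge2$, be independent height functions of dimensions $q_i$, where $\sum q_i=n$. Let $\mu_i>0$ and $b_i\ge0$ satisfy*
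$$\sum_i\mu_i=1,\qquad\sum_i b_i^2/\mu_i=r^2,\qquad0<r<1 .$$
*Then*
$$(1-r^2)^{n/2}\,\mathbb E\Big(1-\sum_ib_iu_i\Big)^{-n}<\prod_i\Big(\frac{q_i}{n\mu_i}\Big)^{q_i/2}.$$

**Proof.** Put $\kappa_i=n/q_i>1$, so that $\sum1/\kappa_i=1$. Define $c_i>b_i$ by
$$c_i^2=b_i^2+\mu_i(1-r^2)/\kappa_i .\tag{3.3.2}$$
By the Cauchy–Schwarz inequality,
$$\Big(\sum c_i\Big)^2\le\sum\mu_i\cdot\sum\frac{c_i^2}{\mu_i}=r^2+(1-r^2)=1 .$$
Hence $1-\sum b_iu_i\ge\sum(c_i-b_iu_i)>0$.

Let $d\omega=t^{n-1}dt/(n-1)!$ on $(0,\infty)$, so that $a^{-n}=\int e^{-ta}\,d\omega$ for $a>0$. Put $Z_i(s)=\mathbb E\,e^{su_i}$. Independence, followed by Hölder's inequality with exponents $\kappa_i$, gives
$$\mathbb E\Big(1-\sum b_iu_i\Big)^{-n}\le\int\prod_ie^{-tc_i}Z_i(tb_i)\,d\omega\le\prod_i\Big(\int e^{-\kappa_itc_i}Z_i(tb_i)^{\kappa_i}\,d\omega\Big)^{1/\kappa_i}.$$
By Lemma 3.2.1, (2.1.2) and (3.3.2),
$$\int e^{-\kappa_itc_i}Z_i(tb_i)^{\kappa_i}\,d\omega\le\int e^{-\kappa_itc_i}S(\kappa_itb_i)\,d\omega=\big(\kappa_i\mu_i(1-r^2)\big)^{-n/2}.\tag{3.3.3}$$
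This inequality is strict whenever $b_i>0$, which holds for some $i$ because $r>0$. Raise (3.3.3) to the power $1/\kappa_i=q_i/n$ and multiply over $i$. ∎

### 3.4. Volumes of the Möbius images

We now work in the setting of Theorem 1.3.2. Put $n_k=\dim N_k$ and $n=d+\sum n_k$. Scale each $g_k$ so that $\lambda_1(g_k)=n_k$, and let $\iota_k$ be its minimal isometric immersion into a unit sphere.

Apply Lemma 2.3.1 to $g_0$ to obtain $h$. A constant multiple of the given product metric then has the form
$$G=G_0\oplus\nu_1g_1\oplus\dots\oplus\nu_mg_m,\qquad\mathrm{tr}_hG_0+\sum_k\nu_k=1,$$
where $G_0$ satisfies (2.2.2). The map
$$\Phi=\big(\Phi_0,\sqrt{\nu_1}\,\iota_1,\dots,\sqrt{\nu_m}\,\iota_m\big)$$
is an isometric immersion of $G$ into a unit sphere.

We compare $G$ with the metric $\hat g=h\oplus n_1g_1\oplus\dots\oplus n_mg_m$. Every factor of $\hat g$ has first eigenvalue one, so
$$\Lambda(\hat g)=\mathrm{Vol}(\hat g)=\Lambda(h)\prod_k\Lambda(g_k).\tag{3.4.1}$$

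**Proposition 3.4.2.** *For every $v$ with $|v|<1$ we have $V(\Phi,v)\le n^{-n/2}\,\mathrm{Vol}(\hat g)$. Equality holds only if $v=0$ and $G=\hat g/n$.*

**Proof.** We have $\mathrm{tr}_{\hat g}G=1$. For $v=0$ the assertion is therefore the arithmetic–geometric mean inequality for the $n$ eigenvalues of $G$ relative to $\hat g$.

Let $r=|v|>0$, and split $v=(v_0,v_1,\dots,v_m)$ according to the components of $\Phi$. For $1\le k\le m$ put
$$\mu_{d+k}=\nu_k,\qquad q_{d+k}=n_k,\qquad b_{d+k}=|v_k|\sqrt{\nu_k}.$$
Then $v\cdot\Phi=u_0+u'$, where $u_0=v_0\cdot\Phi_0$ and $u'=\sum_kb_{d+k}u_{d+k}$. Here $u_{d+k}$ is a height function on $N_k$.

By the Cauchy–Schwarz inequality, $|v_0|\sqrt{\mathrm{tr}_hG_0}+\sum_kb_{d+k}\le r<1$. We may therefore apply Lemma 3.1.1 to the convex function
$$f(s)=\mathbb E\,(1-u'-s)^{-n},$$
the mean being taken over $N_1\times\dots\times N_m$. If $d=0$, this step is omitted.

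The lemma supplies $\mu_i$ and $b_i$ for $i\le d$. For these indices put $u_i=\cos\theta_i$ and $q_i=1$. With sums over $1\le i\le d+m$, we now have
$$\sum\mu_i=1,\qquad\sum b_i^2/\mu_i=r^2,\qquad\mathbb E(1-v\cdot\Phi)^{-n}\le\mathbb E\Big(1-\sum b_iu_i\Big)^{-n}.$$
Since $\det_hG_0\le\mu_1\cdots\mu_d$, we also have
$$\mathrm{Vol}(G)\le\mathrm{Vol}(\hat g)\prod_i(\mu_i/q_i)^{q_i/2}.$$
Substitute both estimates into (2.1.1) and apply Proposition 3.3.1. The result is $V(\Phi,v)<n^{-n/2}\,\mathrm{Vol}(\hat g)$. ∎

### 3.5. End of the proof of Theorems 1.3.1 and 1.3.2

Let $g$ be conformal to $G$. Lemma 2.1.3, Proposition 3.4.2, (3.4.1) and (2.2.1) give
$$\Lambda(g)\le n^{n/2}V(\Phi,v)\le\Lambda(h)\prod_k\Lambda(g_k)\le(4\pi^2\gamma_d)^{d/2}\prod_k\Lambda(g_k).\tag{3.5.1}$$

Suppose that equality holds throughout. By Proposition 3.4.2, $v=0$ and $G=\hat g/n$. By Lemma 2.1.3, $g$ is a constant multiple of $\hat g$. By (2.2.1), the dual lattice of $h$ is densest.

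Conversely, $\Lambda$ is multiplicative on products whose factors have equal first eigenvalues. Hence the metrics described in Theorem 1.3.2 attain the bound. Taking $m=0$ gives Theorem 1.3.1. ∎

## 4. Conformal volume and extreme lattices

### 4.1. Voronoi's theorem

Let $h$ be a flat metric on $\mathbb T^n$ with $\lambda_1(h)=1$. Denote by $C(h)$ the cone of all matrices $\sum w_j\xi_j\xi_j^T$ with $w_j\ge0$. Voronoi proved that a lattice is extreme if and only if it is perfect and eutactic ([V], [Ma]). For the dual lattice of $h$, this says that $h$ lies in the interior of $C(h)$.

The only property of $h$ used in section 3.4 was (2.2.2). So, for every definite $G\in C(h)$ with $\mathrm{tr}_hG=1$, the immersion $\Phi=\Phi_0$ satisfies
$$V(\Phi,v)\le n^{-n/2}\Lambda(h)\qquad\text{for all }|v|<1.\tag{4.1.1}$$

### 4.2. Proof of Theorem 1.4.1

The upper bound in (a) follows from Lemma 2.3.1, (4.1.1) and (2.2.1). Lemma 2.1.3 gives $\Lambda(g)\le n^{n/2}V_c(M,g)$, so the bound is attained when the dual lattice is densest.

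For (b), normalize $\lambda_1(h)=1$ and $\mathrm{tr}_hG=1$. Then $G$ is close to $h/n$ and belongs to $C(h)$. The inequality $\Lambda(g)\le\Lambda(h)$ follows from (4.1.1) and Lemma 2.1.3. It remains to show that $V_c(\mathbb T^n,G)=\mathrm{Vol}(G)$.

*Lower bound.* Let $\Psi$ be a conformal immersion of $G$ into a sphere. After a Möbius transformation we may assume that $\mathbb E\Psi=0$. If $\Psi$ induces $\rho^2G$, then
$$1=\lambda_1(h)\le\mathbb E|d\Psi|_h^2=\mathbb E\rho^2 .$$
Hence $\mathrm{Vol}(\Psi)=\mathrm{Vol}(G)\,\mathbb E\rho^n\ge\mathrm{Vol}(G)$.

*Upper bound.* Put $r=|v|$ and $u=v\cdot\Phi$. We show that
$$P(v):=\frac{V(\Phi,v)}{\mathrm{Vol}(G)}=(1-r^2)^{n/2}\,\mathbb E(1-u)^{-n}\le1 .$$

First let $r$ be small, and let $\mu_*$ be the largest eigenvalue of $G$ relative to $h$. By (2.2.2), each $w_j\le\mu_*$. The characters are orthogonal, so $\mathbb Eu=0$ and $\mathbb Eu^2\le\mu_*r^2/2$. Since $|u|\le r$, Taylor's formula gives, for $r\le1/2$,
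$$P(v)\le1-\frac n2\Big(1-\frac{(n+1)\mu_*}{2}\Big)r^2+C_nr^3 .$$
At $G=h/n$ the bracket equals $(n-1)/(2n)>0$. So there is an $r_0=r_0(n)>0$ such that $P(v)\le1$ whenever $r\le r_0$ and $G$ is close to $h/n$.

Now let $r\ge r_0$. We return to the proofs of Propositions 3.4.2 and 3.3.1, where now every $\kappa_i$ equals $n$. Some index $i$ has $b_i^2/\mu_i\ge r^2/n$. For this index, (3.3.2) gives $\beta:=b_i/c_i\ge r\ge r_0$.

Let $X$ be a random variable with law $e^{-t}d\omega(t)$, and let $R$ be the function of Lemma 3.2.1 for $\cos\theta$. After rescaling $t$, the ratio of the two sides of (3.3.3) is
$$\frac{\mathbb E[S(\beta X)R(\beta X)]}{\mathbb E\,S(\beta X)}\le\mathbb E\,R(\beta X)\le\mathbb E\,R(r_0X)=:1-\varepsilon .$$
The first inequality is Chebyshev's correlation inequality, since $S$ increases and $R$ decreases. The number $\varepsilon>0$ depends only on $n$.

Keep this factor in Hölder's inequality, and use $\prod\mu_i\ge\det_hG$. We obtain
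$$P(v)\le(1-\varepsilon)^{1/n}\,\big({\det}_h(nG)\big)^{-1/2}.$$
The right-hand side is less than one when $G$ is close to $h/n$. This completes the proof. ∎

### 4.3. Towards other flat manifolds

Theorem 1.3.1 shows that on a torus the supremum of $\Lambda$ over conformally flat metrics equals the supremum over flat ones. This fails for flat manifolds in general. Flat Klein bottles have $\Lambda\le4\pi^2$, whereas the metric of [JNP], shown to be maximal in [EGJ], has $\Lambda\approx13.365\pi$.

Our proof relies on the constancy of the amplitudes in section 2.2, which is lost when the holonomy is nontrivial. It would be interesting to find the maximal conformally flat metrics on the remaining closed flat three-manifolds.
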